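\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\title{Super-Approximation Modulo Prime Powers\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dD}{\mathfrak{D}}
\newcommand{\dE}{\mathfrak{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\maketitle

\begin{abstract}
We prove a spectral gap theorem for Chevalley groups over $\F_q[[t]]$. Under a mild restriction on the characteristic, every finite set of matrices with algebraic entries which topologically generates an open subgroup has a spectral gap. In particular, thin groups over $\F_q[t]$ yield expanders modulo the powers of a fixed irreducible polynomial. This is the positive characteristic counterpart of the theorem of Bourgain and Gamburd on $SL_d(\mathbb{Z}/p^n\mathbb{Z})$. The proof runs a depth-doubling induction, reminiscent of the profinite Solovay-Kitaev procedure, inside an approximate subgroup. The usual sum-product theorem, which fails over $\F_q[[t]]$, is replaced by an estimate for linear systems on curves.
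\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $S$ containing $1$, and let $\mu$ be the uniform probability measure on $S$. For a finite quotient $Q$ of $\Gamma$, the \emph{spectral gap} of $(Q,S)$ is $1-\rho$, where $\rho$ is the norm of convolution by $\mu$ on the functions of mean zero on $Q$. A family of quotients gives \emph{expanders} if these gaps are bounded away from zero.

The \emph{super-approximation problem} asks when the congruence quotients of a linear group have this property. It is hardest for \emph{thin} groups, those of infinite index in the ambient arithmetic group, to which property (T) and automorphic methods do not directly apply. In characteristic zero the case of the powers of a fixed prime has been understood for some time. We treat the corresponding case over function fields.

\subsection{Statement of Results}

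Fix $q=p^f$, and put $R=\F_q[[t]]$ and $\K=\F_q((t))$. Let $G$ be the simply connected Chevalley group scheme of an irreducible root system $X_l$, embedded in some $SL_d$ over $\mathbb{Z}$. We assume throughout that
\begin{equation}\label{char}
p\nmid 2(l+1)\ \text{ if } X_l=A_l,\qquad p\geq 5\ \text{ otherwise.}
\end{equation}
Write $K_n$ for the kernel of $G(R)\to G(R/t^nR)$.

\begin{thm}\label{main}
Let $S\subseteq G(R)$ be a finite symmetric set containing $1$, whose matrix entries are algebraic over $\F_q(t)$. Suppose that the closure of $\Gamma=\langle S\rangle$ is open in $G(R)$. Then there exists $\epsilon>0$ such that $(\Gamma K_n/K_n,S)$ has spectral gap at least $\epsilon$ for every $n$.
\end{thm}

\begin{coroll}\label{poly}
Let $P\in\F_q[t]$ be irreducible, and let $S\subseteq G(\F_q[t])$ be a finite symmetric set containing $1$. Suppose that the image $\Gamma_n$ of $\langle S\rangle$ in $G(\F_q[t]/(P^n))$ has index bounded independently of $n$. Then the pairs $(\Gamma_n,S)$ form a family of expanders.
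\end{coroll}

The hypothesis on the index is the conclusion of strong approximation; see Pink \cite{Pink} for the circumstances in which it holds. Note that $SL_2(\F_q[t])$ is not finitely generated, so for $G=SL_2$ every group covered by Corollary \ref{poly} has infinite index.

\begin{coroll}\label{walk}
In the setting of Theorem \ref{main}, the random walk $Y_r$ with step distribution $\mu$ satisfies
\[
\Big|\PP[Y_r\in\gamma K_n]-\frac{1}{|\Gamma K_n/K_n|}\Big|\leq(1-\epsilon)^r
\]
for all $\gamma\in\Gamma$ and all $n,r$. The diameter of $(\Gamma K_n/K_n,S)$ is $O_S(n)$, that is, logarithmic in the order of the group.
\end{coroll}

Our $\epsilon$ is ineffective, and we claim no uniformity in $P$. Super-approximation for arbitrary moduli over $\F_q[t]$ is not proved here.

\subsection{Background}

Bourgain and Gamburd \cite{BG0} introduced the method by which almost all expansion results for thin groups are obtained, and in \cite{BG1} they applied it to $SL_d(\mathbb{Z}/p^n\mathbb{Z})$. Bourgain and Varj\'u \cite{BV} extended this to arbitrary integer moduli, and Salehi Golsefidy \cite{SG} proved the $p$-adic theorem for general perfect groups. The analogue of Theorem \ref{main} for compact simple Lie groups is due to Bourgain and Gamburd \cite{BG2} for $SU(d)$, and to Benoist and de Saxc\'e \cite{BdS} in general.

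In positive characteristic the closest results are those of Bradford \cite{Br2}, for $SL_2(\F_p[t])$, and of Longo and Salehi Golsefidy \cite{LSG}, for more general groups. Both concern square-free moduli, with restrictions on the degrees of the irreducible factors, and leave prime powers open. For prime powers one has the polylogarithmic diameter bounds of Bradford \cite{Br1}, valid for all generating sets. These build on \cite{GaSh,Dinai}, and bounds of this kind are now available for very general finite groups \cite{EMST}. They give only a gap of size $n^{-O(1)}$. Apart from groups which inherit a gap from an arithmetic lattice, we know of no earlier case of Theorem \ref{main}.

The obstacle is that $R$, unlike $\mathbb{Z}_p$, has a large supply of infinite closed proper subrings. Every $u\in t^2R\setminus\{0\}$ gives one, namely $\F_q[[u]]$. The sum-product theorem used in \cite{BG1} is therefore false over $R$, and the exceptions form an uncountable family.

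Our induction doubles the depth, as does the profinite Solovay-Kitaev procedure of \cite{Br1}. The common principle is that the relation $[K_m,K_n]\subseteq K_{m+n}$ makes the group linear between depths $N$ and $2N$, so that control of one such layer can be passed to the next. We apply this to an approximate subgroup in place of a word ball, as Bourgain and Gamburd also did in \cite{BG1}. The new ingredient is the treatment of a single layer. There we convert the approximate subgroup into an almost invariant $\F_p$-subspace, and show that such a subspace is either negligible or fills the layer from some depth onwards. The proof adapts Castelnuovo's classical method for bounding the genus of a curve. It reduces the uncountable family of subrings to finitely many subfields of a global field.

Section \ref{SK} contains the depth-doubling argument, and Section \ref{Chev} the facts we need about $G(R)$. In Section \ref{Esc} we show that the random walk escapes from subalgebras. Section \ref{Curves} concerns linear systems, and Section \ref{Inv} almost invariant subspaces. The results stated above are deduced in Section \ref{Gap}.

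\section{A Depth-Doubling Procedure for Approximate Subgroups}\label{SK}

Asymptotic notation refers to a sequence of integers $n\to\infty$, on which all sets may depend. A \emph{$\kappa$-approximate subgroup} is a finite symmetric set $H\ni1$ such that $H^2$ is covered by $\kappa$ left translates of $H$. Then $|H^r|\leq\kappa^{r-1}|H|$, and homomorphic images of $H$ are again $\kappa$-approximate subgroups. We use the polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao.

\begin{thm}[\cite{GGMT}]\label{PFR}
Let $X$ be a finite non-empty subset of an $\F_p$-vector space with $|X+X|\leq\kappa|X|$. Then $X$ is covered by $(2\kappa)^{O_p(1)}$ cosets of a subspace $W$ with $|W|\leq|X|$.
\end{thm}

For a subspace $W$ of a finite-dimensional vector space and an endomorphism $T$ of that space, put
\[
\delta_W(T)=\dim\,(W+TW)/W .
\]
This is the rank of the map induced by $T$ from $W$ to the quotient by $W$. Clearly
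\begin{equation}\label{subadd}
\delta_W(T+T'),\ \delta_W(TT')\ \leq\ \delta_W(T)+\delta_W(T').
\end{equation}
In the next statement, $\pi_j$ is reduction modulo $K_j$, real subscripts are rounded down, and group elements act by conjugation.

\begin{propn}\label{proc}
Let $K_0\geq K_1\geq\cdots$ be open normal subgroups of a profinite group $K_0$. Let $H\subseteq K_0/K_n$ be $e^{o(n)}$-approximate subgroups. Suppose:
\begin{itemize}
\item[(i)] For $i,j\geq1$ we have $[K_i,K_j]\subseteq K_{i+j}$, the group $K_j/K_{2j}$ has exponent $p$, and $|K_j/K_{j+1}|=p^\omega$.
\item[(ii)] For each $x\in(0,1)$, $\liminf \frac1n\log|\pi_{xn}(H)|>0$.
\item[(iii)] Let $0<x<x'<y<\min(2x,1)$. Suppose that, along a subsequence, $W\leq K_{xn}/K_{yn}$ satisfies $\max_{g\in H^2}\delta_W(g)=o(n)$ and $\liminf\frac1n\dim\pi_{x'n}(W)>0$. Then $\dim W\geq\omega(y-x')n-o(n)$.
\end{itemize}
Then $|H|=p^{\omega n-o(n)}$.
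\end{propn}

\begin{proof}
It suffices to prove the conclusion along a further subsequence of any given one. We may therefore assume that
\[
h(x)=\lim \tfrac1n\log_p|\pi_{xn}(H)|
\]
exists for all $x\in[0,1]$. The function $h$ is non-decreasing and $\omega$-Lipschitz, with $h(0)=0$. We must show that $h(1)=\omega$. Call $x\in(0,1)$ a \emph{growth point} if $h(x')>h(x)$ for all $x'>x$. By (ii) and continuity, there are growth points arbitrarily close to $0$.

For $0<x<y\leq1$ put $X_r=\pi_{yn}(H^r)\cap(K_{xn}/K_{yn})$. Counting fibres gives
\[
|\pi_{yn}(H)|\leq|\pi_{xn}(H)|\,|X_2|,\qquad |\pi_{xn}(H)|\,|X_r|\leq|\pi_{yn}(H^{r+1})| .
\]
Hence, for each fixed $r\geq2$,
\begin{equation}\label{fibre}
|X_r|=p^{(h(y)-h(x))n+o(n)} .
\end{equation}

Now let $x$ be a growth point and $x<y<\min(2x,1)$. By (i), $K_{xn}/K_{yn}$ is an $\F_p$-vector space for large $n$. Since $X_2+X_2\subseteq X_4$, Theorem \ref{PFR} provides a subspace $W$ with $|W|\leq|X_2|$, of which $e^{o(n)}$ cosets cover $X_2$. Choose $x_0\in X_2$ in the most popular coset, and let $Y=(X_2-x_0)\cap W$. Then $Y\subseteq X_4$, and the sizes of $Y$, $W$ and $X_2$ agree up to factors $e^{o(n)}$. For $g\in H^2$ we have $Y+gY\subseteq X_{12}$, so
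\[
|W+gW|=\frac{|W|^2}{|W\cap gW|}\leq e^{o(n)}\frac{|Y|^2}{|W\cap gW|}\leq e^{o(n)}|Y+gY|\leq e^{o(n)}|W| .
\]
Thus $\delta_W(g)=o(n)$, uniformly in $g$.

For $x<x'<y$, the set $\pi_{x'n}(X_2)$ is covered by $e^{o(n)}$ cosets of $\pi_{x'n}(W)$. Applying (\ref{fibre}) to $x$ and $x'$ gives $\dim\pi_{x'n}(W)\geq(h(x')-h(x))n-o(n)$. So (iii) applies, and yields $h(y)-h(x)\geq\omega(y-x')$. Let $x'$ decrease to $x$. We find that $h$ has slope $\omega$ on $[x,\min(2x,1)]$.

In particular $3x/2$ is again a growth point, if it is less than $1$. After finitely many repetitions we see that $h$ has slope $\omega$ on $[x,1]$. As $x$ may be arbitrarily small, $h(1)=\omega$.
\end{proof}

\begin{rmrk}
In \cite{Br1} each doubling of the depth multiplies the word length by a constant, and the induction starts at a bounded depth. Here a bounded power of $H$ is essentially no larger than $H$, so doubling is free. The price is that the induction must start at a depth proportional to $n$, where no complete layer is given to us.
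\end{rmrk}

\section{Chevalley Groups over $R$}\label{Chev}

Let $\g$ be the Lie algebra of $G$ over $\F_p$, let $D=\dim\g$, and let $e_\beta$ and $x_\beta(s)$ be the root vectors and root elements. We use the following standard facts.
\begin{itemize}
\item[(a)] We have $[K_i,K_j]\subseteq K_{i+j}$. For $1\leq J\leq N$ there is an isomorphism $K_N/K_{N+J}\cong\g\otimes R/t^JR$, compatible with reduction in $J$, under which conjugation becomes $\Ad$.
\item[(b)] The map $\Ad(x_\beta(s))$ is a polynomial in $s$ of degree less than $p$, beginning $1+s\ad e_\beta$.
\item[(c)] The Lie algebra $\g$ is absolutely simple and generated by the $e_\beta$.
\end{itemize}
Condition (\ref{char}) is used for (b) and (c); for the latter see \cite{Hog}. By (a), hypothesis (i) of Proposition \ref{proc} holds with $\omega=fD$. By (c) and Burnside's theorem, the non-empty products of the $\ad e_\beta$ span $\End(\g)$.

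\begin{lem}\label{open}
Let $\Lambda\leq G(R)$ have open closure. Then:
\begin{itemize}
\item[(i)] $\Ad(\Lambda)$ spans $\End(\g\otimes\K)$ over $\K$.
\item[(ii)] Any subfield of $\K$ containing the traces of $\Ad(\Lambda)$ is dense in $\K$.
\item[(iii)] $[\Lambda,\Lambda]$ has open closure.
\end{itemize}
\end{lem}

\begin{proof}
Suppose the closure contains $K_M$, with $M\geq1$. Let $I$ be the additive group generated by the $\Ad(u)-1$, for $u\in K_M$. It is closed under multiplication. Apply (b) to the $\F_p$-multiples of $s\in t^MR$ and invert a Vandermonde matrix. This shows that $s\ad e_\beta\in I$. Hence $I\supseteq t^{M'}\End(\g\otimes R)$ for some $M'$. Every element of $I$ is a limit of integer combinations of elements of $\Ad(\Lambda)$, and (i) and (ii) follow.

Let $j>\max(M,M')$. By (a), the commutators of $K_M$ with $K_j$ generate a subgroup of $K_j/K_{2j}$ which contains $K_{j+M'}/K_{2j}$. So $K_i\subseteq[K_M,K_M]K_{i+1}$ for all large $i$, which gives (iii).
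\end{proof}

\begin{lem}\label{mult}
Let $K_M\leq U\leq G(R)$, with $M\geq1$, and let $n\geq2M$. A complex representation of $U/K_n$ which is non-trivial on $K_{n-1}$ has dimension at least $q^{\lfloor n/2\rfloor-M}$.
\end{lem}

\begin{proof}
Put $j=\lfloor n/2\rfloor$. The restriction to $K_{n-j}/K_n\cong\g\otimes R/t^jR$ contains a character corresponding to some $\xi\in\g^*\otimes R/t^jR$ with $\xi\not\equiv0$ mod $t$. By (c), there is a root $\beta$ with $\xi\circ\ad e_\beta\not\equiv0$ mod $t$. By (b), for $s\in t^MR$ the element $x_\beta(s)$ fixes $\xi$ only if $s\in t^jR$. So the character has at least $q^{j-M}$ conjugates, all of which occur in the representation.
\end{proof}

\section{Escape from Subalgebras}\label{Esc}

From now on $S$, $\Gamma$ and $\mu$ are as in Theorem \ref{main}. Let $k\subseteq\K$ be a finite extension of $\F_q(t)$ containing the entries of $S$, and put $E=\End_k(\g\otimes k)$.

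\begin{defn}
Let $k'\subseteq k$ be a subfield of finite index. A unital $k'$-subalgebra $E'\subseteq E$ is \emph{degenerate} if it does not span $E$ over $k$, or if its traces lie in a subfield which is not dense in $\K$.
\end{defn}

\begin{propn}\label{escape}
For each such $k'$ there exists $\rho<1$ such that, for every degenerate $k'$-subalgebra $E'$, every $\gamma_0\in\Gamma$ and every $m$,
\[
\mu^{*m}\{\gamma:\Ad(\gamma_0^{-1}\gamma)\in E'\}\leq\rho^m .
\]
\end{propn}

In characteristic zero, estimates of this kind are proved in \cite{SGV}. We use a version of Furstenberg's argument \cite{Fur}. A \emph{mean} is a finitely additive probability measure defined on all subsets.

\begin{lem}\label{furst}
Let $V$ be a finite-dimensional vector space over a global function field $k'$, and let $\Lambda\leq GL(V)$ have connected perfect Zariski closure. Then there is no $\Lambda$-invariant mean on $\PP(V)\setminus\PP(V^\Lambda)$.
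\end{lem}

\begin{proof}
After a finite extension of $k'$, all composition factors of $V$ are absolutely irreducible. By perfectness, $\Lambda$ has determinant $1$ on every subquotient, and $V/V^\Lambda$ has no non-zero invariant vector. Projecting to this quotient, we may assume $V^\Lambda=0$. We argue by induction on $\dim V$.

Suppose that an invariant mean exists. Let $V_1$ be an irreducible submodule, and let $V_2$ be maximal among submodules meeting $V_1$ trivially. By induction $\PP(V_2)$ has mass zero, so we obtain an invariant mean on $\PP(V/V_2)$. Replace $V$ by $V/V_2$. Now $V_1$ is the only irreducible submodule. This remains true after any extension of scalars, since the composition factors are absolutely irreducible and $\operatorname{Hom}_\Lambda$ commutes with such extensions.

There is a place $w$ of $k'$ at which $\Lambda$ is unbounded on $V_1$. Otherwise its traces on $V_1$ would lie in the finite constant field. Its image in $GL(V_1)$ would then be finite by Burnside's theorem, hence trivial by connectedness, which it is not.

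The mean induces an invariant Borel probability measure $\nu$ on the compact space $\PP(V\otimes k'_w)$. Let $Y$ be a subspace of least dimension with $\nu(\PP(Y))>0$. Distinct translates of $\PP(Y)$ meet in null sets, so there are only finitely many of them. By connectedness $Y$ is invariant, and so contains $V_1$. Thus $\Lambda$ is unbounded in $SL(Y)$.

Choose $\gamma_i\in\Lambda$ which, after rescaling, converge on $Y$ to a non-zero singular map $T$. By minimality $\PP(\ker T)$ is null. Letting $i\to\infty$ in the invariance of $\nu|_{\PP(Y)}$ under $\gamma_i$, we see that this measure is supported on $\PP(TY)$. This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{escape}]
Let $\Gamma$ act on the $k'$-vector space $E$ by left multiplication through $\Ad$. Let $\Gamma_0$ be the preimage of the identity component of the Zariski closure. A sufficiently late term $\Gamma_1$ of the derived series of $\Gamma_0$ has connected perfect Zariski closure, and is normal in $\Gamma$. By Lemma \ref{open} (iii), $\Gamma_1$ has open closure in $G(R)$. By parts (i) and (ii) of that lemma, no degenerate $E'$ contains $\Ad(\Gamma_1)$. As $1\in E'$, no degenerate $E'$ is stable under $\Gamma_1$.

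Let $\mathcal{X}$ be the set of all $\Gamma$-translates of degenerate $k'$-subalgebras. It embeds in the projective space of the exterior algebra of $E$ over $k'$, and by normality it contains no fixed point of $\Gamma_1$. By Lemma \ref{furst}, $\mathcal{X}$ has no $\Gamma$-invariant mean. Hence $\ell^2(\mathcal{X})$ has no almost invariant vectors. As $1\in S$, the norm $\rho$ of $\mu$ on $\ell^2(\mathcal{X})$ is less than $1$.

Finally, $\Ad(\gamma_0^{-1}\gamma)\in E'$ implies $\gamma E'=\gamma_0E'$. The probability of this event is a matrix coefficient of $\mu^{*m}$ between unit vectors.
\end{proof}

Taking $k'=E'=k$, we obtain $\rho_0<1$ such that, for every $A\subseteq\Gamma$,
\begin{equation}\label{many}
|\Ad(A)|\geq\rho_0^{-m}\mu^{*m}(A).
\end{equation}

\section{Linear Systems on Curves}\label{Curves}

Degrees of divisors and dimensions of Riemann-Roch spaces $L(\cdot)$ are taken over $\F_p$. The constant field of $k$ is $\F_q$. So for an effective divisor $\dE$ on any infinite subfield of $k$, we have $\dim L(\dE)\leq\deg\dE+f$.

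Fix a non-zero effective divisor $\dD$ on $k$, not involving the $t$-adic place given by $k\subseteq\K$, such that the entries of $\Ad(S)$ lie in $L(\dD)$. Then the entries of $\Ad(S^m)$ lie in $L(m\dD)\subseteq R$. Moreover,
\begin{equation}\label{liouville}
\text{a non-zero element of $L(m\dD)$ has $t$-adic valuation at most $m\deg\dD$.}
\end{equation}

Let $V\subseteq L(m\dD)$ be an $\F_p$-subspace with $1\in V$ and $\dim V>f$, and let $k_0$ be the field that it generates. Let $\dE$ be the least divisor on $k_0$ with $V\subseteq L(\dE)$, and put $d=\deg\dE$. Then $\dE$ is effective, and its pullback to $k$ is at most $m\dD$. Hence
\begin{equation}\label{index}
\dim V-f\ \leq\ d\ \leq\ \frac{m\deg\dD}{[k:k_0]} .
\end{equation}

\begin{lem}\label{subfields}
The field $k$ has only finitely many subfields of any given finite index.
\end{lem}

\begin{proof}
Let $[k:k']=e$. The minimal polynomial of $t$ over $k'$ has a non-constant coefficient $x$. As $x$ is an elementary symmetric function of at most $e$ conjugates of $t$, its degree as a function on $k$ is at most $e$ times that of $t$. There are finitely many such $x$. Each extension $k/\F_p(x)$ is simple, because $\F_p(x)$ has degree of imperfection one, so it has finitely many intermediate fields.
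\end{proof}

We need two results from linear algebra. The first goes back to Flanders \cite{Fl}.

\begin{lem}\label{flanders}
Let $\mathcal{T}$ be a set of linear maps between two finite-dimensional spaces, closed under addition and under multiplication by an infinite subfield of the scalars. If $T_0\in\mathcal{T}$ has maximal rank, then $T(\ker T_0)\subseteq\operatorname{im}T_0$ for all $T\in\mathcal{T}$.
\end{lem}

\begin{proof}
Otherwise $T_0+cT$ has larger rank than $T_0$ for all but finitely many $c$.
\end{proof}

The second is the linear Kneser theorem, proved for separable extensions in \cite{HLX} and in general by Bachoc, Serra and Z\'emor. Here $XY$ denotes the span of the products.

\begin{thm}[\cite{BSZ}]\label{kneser}
Let $X,Y$ be non-zero subspaces of a finite field extension $\Omega$ of some base field. Let $\Omega_0$ be the subfield $\{z:zXY\subseteq XY\}$. Then $\dim XY\geq\dim X+\dim Y-\dim\Omega_0$.
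\end{thm}

Suppose that $1\in Y$ and that $Y$ generates $\Omega$. If $\Omega_0\neq\Omega$, then $\dim\Omega_0Y\geq2\dim\Omega_0$. Applying the theorem to $X$ and $\Omega_0Y$, we get
\begin{equation}\label{kn}
XY=\Omega\quad\text{or}\quad\dim XY\geq\dim X+\tfrac12\dim Y .
\end{equation}

Let $F=\F_p(\lambda)$, with $\lambda$ a new indeterminate. A subscript $F$ denotes extension of scalars from $\F_p$ to $F$. The point of the next proposition is that the number of products needed is bounded in terms of $r$ and $d/\dim V$ alone.

\begin{propn}\label{castel}
Let $V,k_0,\dE,d$ be as above, with $\dim V\geq4f$, and put $s=\lceil8d/\dim V\rceil$. For every $r\geq1$ there is an $F$-subspace
\[
V^{(r)}\subseteq L((r+s)\dE)_F
\]
of codimension at most $sd+f$, each element of which is a sum of at most $r2^s$ products of at most $r+s$ elements of $V_F$.
\end{propn}

\begin{proof}
Regard $\Omega=k_0(\lambda)$ as a function field over $F$. Its constant field $\mathfrak{c}$ has degree at most $f$ over $F$. As $F$ is infinite, some $x\in V_F$ has pole divisor exactly $\dE$. Then $[\Omega:F(x)]=d$. Let $B_0$ be the $F(x)$-span of $V$. It contains $1$ and generates $\Omega$.

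We claim that $\dim_{F(x)}B_0\geq\dim V-2f$. Let $V_1$ be a complement to $V_F\cap(\mathfrak{c}+\mathfrak{c}x)$ in $V_F$, and suppose that $\sum_jx^ju_j=0$ with $u_j\in V_1$. Put $z_i=\sum_{j\geq i}x^{j-i}u_j$, so that $z_0=0$ and $xz_{i+1}=z_i-u_i$. If $z_i$ is constant, then $xz_{i+1}$ has poles bounded by $\dE$, so $z_{i+1}$ has no pole on the support of $\dE$. It has no poles elsewhere, so it is constant too. Thus every $u_i$ lies in $\mathfrak{c}+\mathfrak{c}x$, and is zero. An $F$-basis of $V_1$ is therefore independent over $F(x)$, which proves the claim.

Put $Y_0=V_F$. Given $Y_i$, let $B_i$ be its $F(x)$-span. Choose $y_i\in V_F$ for which the multiplication map $B_i\to\Omega/B_i$ has maximal rank $a$ over $F(x)$, and put $Y_{i+1}=Y_i+y_iY_i$. Let $Z$ be the kernel of this map. With dimensions over $F(x)$,
\[
\dim Z=\dim B_i-a,\qquad\dim B_{i+1}=\dim B_i+a .
\]
By Lemma \ref{flanders}, $ZB_0\subseteq B_{i+1}$. If $Z=0$, then $a\geq\dim B_0$. Otherwise (\ref{kn}) gives $B_{i+1}=\Omega$ or $a\geq\frac14\dim B_0$. So until $\Omega$ is reached, each step increases the dimension by at least $\frac18\dim V$. Hence $B_s=\Omega$.

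Thus $Y_s$ contains $d$ elements which are independent over $F(x)$. The space $V^{(r)}=\sum_{j<r}x^jY_s$ consequently has $F$-dimension at least $rd$. Its elements have the stated form, so it lies in $L((r+s)\dE)_F$, which has dimension at most $(r+s)d+f$.
\end{proof}

\section{Almost Invariant Subspaces}\label{Inv}

We now establish the statement which will give hypothesis (iii) of Proposition \ref{proc}.

\begin{propn}\label{key}
There is a constant $C_1$, depending only on $G$, $q$ and $S$, with the following property. Fix $\alpha\in(0,1)$, and let $m=2\lfloor\alpha n/2\rfloor$ and $j\leq J\leq n$. Let $A\subseteq S^m$ be symmetric, and let $W$ be an $\F_p$-subspace of $\g\otimes R/t^JR$. Suppose:
\begin{itemize}
\item[(i)] $\mu^{*m}(A)\geq e^{-o(n)}$;
\item[(ii)] $\max_{a\in A}\delta_W(\Ad a)=o(n)$;
\item[(iii)] the image of $W$ modulo $t^j$ has dimension at least $cn$, for some fixed $c>0$.
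\end{itemize}
Then $\dim W\geq fD(J-j)-C_1m-o(n)$.
\end{propn}

We quote two further results. The first is the linear bound for the slice rank of a $3$-tensor in terms of its analytic rank, due to Cohen and Moshkovitz and to Adiprasito, Kazhdan and Ziegler.

\begin{thm}[\cite{CM,AKZ}]\label{slice}
Let $p$ be odd, and let $\Phi:V\times W\to Z$ be a bilinear map of finite $\F_p$-spaces which vanishes on a proportion at least $p^{-r}$ of all pairs. Then there are subspaces $V_0\subseteq V$, $W_0\subseteq W$ and $Z_0\subseteq Z$ such that $\Phi(V_0,W_0)\subseteq Z_0$ and
\[
\operatorname{codim}V_0+\operatorname{codim}W_0+\dim Z_0=O(r).
\]
\end{thm}

The second is Razmyslov's central polynomial.

\begin{thm}[see \S1.4 of \cite{Rowen}]\label{central}
There is a multilinear non-commutative polynomial $\Psi(X_1,\ldots,X_{D^2};Y_1,\ldots,Y_u)$ with integer coefficients, alternating in the $X_i$, whose values on $D\times D$ matrices over any field are scalar and not all zero.
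\end{thm}

The following lemma passes from a large set of multipliers to a large subspace of them.

\begin{lem}\label{linearise}
Let $W$ be an $\F_p$-subspace of $\mathcal{M}=\g\otimes R/t^JR$. Let $L\subseteq R$ be an $\F_p$-subspace of dimension $O(n)$, and let $\emptyset\neq\Sigma\subseteq L$ satisfy $\max_{a\in\Sigma}\delta_W(a)=o(n)$. Then there is a subspace $V_0\subseteq L$ with $\dim V_0\geq\log_p|\Sigma|-o(n)$, such that $\delta_{W_F}(y)=o(n)$ uniformly for $y\in(V_0)_F$.
\end{lem}

\begin{proof}
For $\underline{w}=(w_1,\ldots,w_i)\in W^i$, let $V_{\underline{w}}$ be the space of $a\in L$ with $aw_1,\ldots,aw_i\in W$. Averaging over $\underline{w}$, put
\[
N_i=\mathbb{E}\,|V_{\underline{w}}|=\sum_{a\in L}p^{-i\delta_W(a)} .
\]
This sequence is non-increasing, and lies between $1$ and $p^{O(n)}$. Let $i_0\to\infty$ so slowly that $N_{i_0}\geq|\Sigma|p^{-o(n)}$. For some $i<i_0$ we have $N_{i+1}\geq\theta N_i$, where $\theta=p^{-O(n/i_0)}=p^{-o(n)}$.

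Let $b_{\underline{w}}$ be the proportion of pairs $(a,w)\in V_{\underline{w}}\times W$ with $aw\in W$. Then $N_{i+1}=\mathbb{E}\,[b_{\underline{w}}|V_{\underline{w}}|]$, with $\underline{w}\in W^i$. The tuples with $b_{\underline{w}}<\theta/3$ contribute at most $\theta N_i/3$ to this expectation, as do those with $|V_{\underline{w}}|<\theta N_i/3$. So some $\underline{w}$ is of neither kind.

Apply Theorem \ref{slice} to the multiplication map $V_{\underline{w}}\times W\to\mathcal{M}/W$. The resulting $V_0$ has the required dimension. Every $y\in(V_0)_F$ maps $(W_0)_F$ into $(Z_0)_F$ modulo $W_F$, so $\delta_{W_F}(y)\leq\operatorname{codim}W_0+\dim Z_0=o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Constants written $C_i$, $c_i$ or $O(\cdot)$ are independent of $\alpha$, and $n$ is large. Call a family of operators \emph{cheap} if $\delta_W$ (or $\delta_{W_F}$) is uniformly $o(n)$ on it. By (\ref{subadd}), a bounded number of sums and products preserves cheapness. The bound on that number is allowed to depend on $\alpha$.

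\medskip
\emph{Step 1: many cheap scalars.} By (i) and Proposition \ref{escape}, the $k$-algebra generated by $\Ad(A)$ is not degenerate, so it equals $E$. Hence $E$ has a basis $b_1=1,b_2,\ldots,b_{D^2}$ consisting of products of at most $D^2$ elements of $\Ad(A)$.

By multilinearity we may choose $Y_1,\ldots,Y_u$ from this basis so that $\Psi(b_1,\ldots,b_{D^2};Y_1,\ldots,Y_u)$ is a non-zero scalar $z$. Since $\Psi$ is alternating, replacing $b_i$ in the $i$th place by $T=\sum_lT_lb_l$ changes the value to $zT_i$. Let $\Sigma$ consist of $z$ and all the scalars $zT_i$, where $T=\Ad(a)b_l$ for some $a\in A$ and some $l$. Then $\Sigma$ is cheap, and $\Sigma\subseteq L(C_2m\dD)$. The coordinates of $\Ad(a)$ determine it, so (\ref{many}) gives
\[
|\Sigma|\geq|\Ad(A)|^{1/D^2}\geq p^{2c_1m}.
\]

\medskip
\emph{Step 2: a cheap linear system generating a dense field.} Lemma \ref{linearise} gives $V_0\subseteq L(C_2m\dD)$ with $\dim V_0\geq c_1m$ and $(V_0)_F$ cheap. By (\ref{index}), the field generated by $V_0$ has index $O(1)$ in $k$. Adjoining $1$ and $O(1)$ elements of $\Sigma$, we obtain a subspace $V\subseteq L(C_2m\dD)$ which generates a field $k_0\supseteq\Sigma$. The space $V_F$ is still cheap. By Lemma \ref{subfields}, $k_0$ belongs to a finite set of fields independent of $n$.

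The space $E'=\sum_ik_0b_i$ contains $1$ and is stable under left multiplication by $\Ad(A)$. So it is a $k_0$-algebra containing $\Ad(A)$, with $E'\otimes_{k_0}k=E$. It is therefore central simple over $k_0$, and its traces, being reduced traces, lie in $k_0$. By (i) and Proposition \ref{escape}, $E'$ is not degenerate. Hence $k_0$ is dense in $\K$.

\medskip
\emph{Step 3: almost all operators are cheap.} Apply Proposition \ref{castel} to $V$. By (\ref{index}) we have $c_1m-f\leq d=O(m)$, so $s=O(1)$. Since $V\subseteq R$, the divisor $\dE$ does not involve the $t$-adic place. Since $k_0$ is dense, its local ring at that place maps onto $R/t^JR$. By the Riemann-Roch theorem,
\[
L((r+s)\dE)\longrightarrow R/t^JR
\]
is surjective as soon as $(r+s)d\geq fJ+O(1)$. We may take $r$ bounded in terms of $\alpha$. Then $V^{(r)}$ is cheap, and its image in
\[
R'=(R/t^JR)_F=\F_q(\lambda)[t]/(t^J)
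\]
has codimension $O(m)$ over $F$.

Let $\mathcal{T}$ be the image of $\sum_iV^{(r)}b_i$ in the matrix ring $M_D(R')$. It is a cheap $F$-subspace. The determinant of $b_1,\ldots,b_{D^2}$ with respect to the standard basis of $E$ has valuation $O(m)$, by (\ref{liouville}). So $\sum_iR'b_i$ has codimension $O(m)$ in $M_D(R')$, and hence so does $\mathcal{T}$.

\medskip
\emph{Step 4: conclusion.} Apply Lemma \ref{flanders} to the maps $W_F\to(R')^D/W_F$ induced by $\mathcal{T}$. We obtain $W_1\subseteq W_F$ of codimension $o(n)$ such that
\[
\dim\mathcal{T}W_1\leq\dim W+o(n).
\]
By (iii), some $w\in W_1$ is non-zero modulo $t^j$. Then $M_D(R')w$ contains $t^j(R')^D$, which has dimension $fD(J-j)$ over $F$. Therefore $\dim\mathcal{T}w\geq fD(J-j)-O(m)$, and the proposition follows.
\end{proof}

\section{Spectral Gap and Random Walks}\label{Gap}

The remaining argument is that of Bourgain and Gamburd \cite{BG0}, which uses the multiplicity method of Sarnak and Xue \cite{SX}. Let $\mu_n$ be the image of $\mu$ in $G(R)/K_n$. Norms are taken with respect to counting measure. We need the weighted Balog-Szemer\'edi-Gowers lemma.

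\begin{thm}[see \S1.4 of \cite{Tao}]\label{BSG}
Let $\nu$ be a symmetric probability measure on a finite group, and suppose $\|\nu*\nu\|_2\geq\kappa^{-1}\|\nu\|_2$, where $\kappa\geq2$. Then there are a $\kappa^{O(1)}$-approximate subgroup $H$ and an element $g$ with $|H|\leq\kappa^{O(1)}\|\nu\|_2^{-2}$ and $\nu(gH)\geq\kappa^{-O(1)}$.
\end{thm}

\begin{propn}\label{flat}
For every $\eta>0$ there exists $C\in\mathbb{N}$ such that $\|\mu_n^{*Cn}\|_2^2\leq q^{-(D-\eta)n}$ for all large $n$.
\end{propn}

\begin{proof}
Suppose not. Then there is a sequence $n=n_i\to\infty$ along which the inequality fails with $C=2^i$. The norms $\|\mu_n^{*2^jn}\|_2$, for $0\leq j\leq i$, are non-increasing and lie between $q^{-Dn/2}$ and $1$. So for some $j<i$, the measure $\nu=\mu_n^{*2^jn}$ satisfies
\[
\|\nu*\nu\|_2\geq q^{-Dn/2i}\|\nu\|_2,\qquad\|\nu\|_2^2>q^{-(D-\eta)n}.
\]
Theorem \ref{BSG} yields $e^{o(n)}$-approximate subgroups $H\subseteq G(R)/K_n$ with
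\begin{equation}\label{small}
|H|\leq q^{(D-\eta)n+o(n)},\qquad\nu(gH)\geq e^{-o(n)}.
\end{equation}

Fix $\alpha\in(0,1)$ and put $m=2\lfloor\alpha n/2\rfloor$. The measure $\nu$ is an average of left translates of $\mu_n^{*m/2}$. So $\mu_n^{*m/2}(g'H)\geq e^{-o(n)}$ for some $g'$, and by symmetry $\mu_n^{*m}(H^2)\geq e^{-o(n)}$. Thus the symmetric set
\[
A=\{\gamma\in S^m:\gamma K_n\in H^2\}
\]
satisfies $\mu^{*m}(A)\geq e^{-o(n)}$.

We check the hypotheses of Proposition \ref{proc}, with $K_0=G(R)$ and $\omega=fD$. Hypothesis (i) was noted in Section \ref{Chev}.

For (ii), given $x$, choose $\alpha<x/\deg\dD$. By (\ref{liouville}), distinct elements of $\Ad(A)$ remain distinct modulo $t^{\lfloor xn\rfloor}$. By (\ref{many}), $\pi_{xn}(H^2)$ is exponentially large in $n$, and hence so is $\pi_{xn}(H)$.

For (iii), identify $K_{xn}/K_{yn}$ with $\g\otimes R/t^JR$, where $J=\lfloor yn\rfloor-\lfloor xn\rfloor$. Apply Proposition \ref{key} with $j=\lfloor x'n\rfloor-\lfloor xn\rfloor$. It gives
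\[
\dim W\geq fD(y-x')n-C_1\alpha n-o(n).
\]
Since $\alpha$ is arbitrary and $C_1$ does not depend on it, (iii) holds.

Proposition \ref{proc} now gives $|H|=q^{Dn-o(n)}$, contradicting (\ref{small}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U$ be the closure of $\Gamma$, and choose $M\geq1$ with $K_M\leq U$. We must bound $\|\sigma(\mu)\|$ away from $1$ as $\sigma$ ranges over the non-trivial continuous irreducible unitary representations of $U$. Take $C$ from Proposition \ref{flat} with $\eta=1/4$.

Let $n$ be least such that $\sigma$ is trivial on $K_n\cap U$. If $n$ is large, then Lemma \ref{mult} and Plancherel's formula give
\[
q^{\lfloor n/2\rfloor-M}\|\sigma(\mu)\|^{2Cn}\leq|U/K_n|\,\|\mu_n^{*Cn}\|_2^2=O(q^{n/4}).
\]
Hence $\|\sigma(\mu)\|\leq q^{-1/(10C)}$ for all $n$ beyond some $n_0$. Only finitely many $\sigma$ have $n\leq n_0$. Each of these satisfies $\|\sigma(\mu)\|<1$, because $1\in S$ and $\Gamma$ is dense in $U$.
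\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
The completion of $\F_q[t]$ at $P$ is $\F_{q'}[[P]]$, where $q'=q^{\deg P}$, and $t$ is algebraic over $\F_{q'}(P)$. The bound on the index says that the closure of $\langle S\rangle$ is open. Apply Theorem \ref{main} with $q'$ and $P$ in place of $q$ and $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{walk}]
Put $Q=\Gamma K_n/K_n$. The difference between the point mass at $1$ and the uniform measure on $Q$ has mean zero and norm at most $1$. Convolving $r$ times with $\mu$ reduces its norm to at most $(1-\epsilon)^r$, which gives the stated inequality. Once $(1-\epsilon)^r<1/|Q|$, every element of $Q$ has positive probability. Since $\log|Q|=O(n)$, this happens for some $r=O_S(n)$.
\end{proof}

\end{document}
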